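\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Pick interpolation on the tridisk and the ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\sc Abstract:} A Pick problem asks for a holomorphic function of modulus at most one with prescribed values at finitely many nodes. We construct a solvable Pick problem on the tridisk that has no rational solution, and indeed no algebraic one. This answers a question in Knese's survey of rational inner functions. For the same nodes, the set of attainable values is not semialgebraic. If the nodes vary, then on every bounded symmetric domain other than the disk and the bidisk the solvable $N$-point problems form, for large $N$, a set that is not definable in any o-minimal structure. For the ball, $N=8$ suffices.

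\section{Introduction}

Pick's theorem says that there is a holomorphic $f:\D\to\overline\D$ with $f(\lambda_j)=y_j$ for $1\le j\le N$ exactly when the matrix $[(1-y_i\bar y_j)/(1-\lambda_i\bar\lambda_j)]$ is positive semidefinite. In that case $f$ can be taken to be a finite Blaschke product. So both the test for solvability and the solution are algebraic. We ask how much of this survives in several variables.

For a bounded domain $\Omega\subset\C^d$, let $\cS(\Omega)$ be the closed unit ball of $H^\infty(\Omega)$.

\begin{definition}
The Pick body of a finite set $\Lambda\subset\Omega$ is
$\cP(\Lambda)=\{f|_\Lambda: f\in\cS(\Omega)\}\subset\C^\Lambda$.
The $N$-th Pick set of $\Omega$ is
\[
\cP_N(\Omega)=\{(\lambda_1,\dots,\lambda_N,f(\lambda_1),\dots,f(\lambda_N)):\ \lambda_j\in\Omega,\ f\in\cS(\Omega)\}.
\]
\end{definition}

The bidisk behaves like the disk, by a theorem of J. Agler (see \cite{AM}).

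\begin{theorem}\label{agler}
There is $f\in\cS(\D^2)$ with $f(z_j,w_j)=y_j$ for $1\le j\le N$ if and only if there are positive semidefinite matrices $A,B$ with
\[
1-y_i\bar y_j=(1-z_i\bar z_j)A_{ij}+(1-w_i\bar w_j)B_{ij}.
\]
In that case $f$ can be taken to be rational and inner.
\end{theorem}

By the Tarski--Seidenberg theorem, $\cP_N(\D^2)$ is therefore semialgebraic. That the Pick bodies of the bidisk are semialgebraic is due to B. Cole and J. Wermer (see \cite{Sol}).

In \cite{Kn}, G. Knese points out that for $\D^d$, $d\ge3$, no interpolation theorem is known, in the sense of a reduction to a search over a finite dimensional set. He lists the following as open.

\begin{question}\label{q1}
If a Pick problem on $\D^d$, $d\ge 3$, has a solution, does it have a rational inner solution?
\end{question}

To make the request for an interpolation theorem precise, one must say how the finite dimensional set may be described. We allow any o-minimal expansion of the real field (see Section~\ref{prelim}). This covers every criterion written with finitely many real quantifiers, polynomial inequalities, matrix positivity conditions, real exponentials and logarithms, and real analytic functions restricted to compact boxes \cite{DM}.

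\begin{question}\label{q2}
Are the Pick sets of the polydisk and of the ball semialgebraic? Are they at least definable in an o-minimal structure?
\end{question}

For three nodes the answer to Question~\ref{q1} is yes, by work of \L. Kosi\'nski \cite{Ko} and Knese \cite{Kn3}. The three point problem on the ball was solved by Kosi\'nski and W. Zwonek \cite{KZ}. For any number of nodes there are criteria that involve infinite families of kernels; see \cite[Ch.~13]{AM} and \cite{BC}.

We show that the answer to both questions is no. Call a holomorphic function $f$ \emph{algebraic} if $P(z,f(z))\equiv0$ for some non-zero polynomial $P$. In Section~\ref{fixed} we prove:

\begin{theorem}\label{thmA}
Let $d\ge3$. There is a finite set $\Lambda\subset\D^d$ such that
\begin{enumerate}
\item[(i)] there is a holomorphic $f:\D^d\to\D$ that agrees on $\Lambda$ with no algebraic function in $\cS(\D^d)$;
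\item[(ii)] the Pick body $\cP(\Lambda)$ is not semialgebraic.
\end{enumerate}
\end{theorem}

In particular $\cP(\Lambda)$ is not a projection of the feasible set of a finite semidefinite program.

We always realize a bounded symmetric domain as the open unit ball of a norm on $\C^d$, and we identify linearly equivalent domains. In Sections~\ref{moving} and \ref{ball} we prove:

\begin{theorem}\label{thmB}
Let $\Omega$ be a bounded symmetric domain. If $\Omega$ is $\D$ or $\D^2$, then every $\cP_N(\Omega)$ is semialgebraic. Otherwise, for all large $N$, the set $\cP_N(\Omega)$ is not definable in any o-minimal expansion of the real field. If $\Omega$ is not a polydisk, this holds for all $N\ge8$.
\end{theorem}

The method comes from the study of norm preserving extensions by Kosi\'nski and J. McCarthy \cite[Secs.~2 and 3]{KM}. Building on an idea of P. Thomas \cite{Th}, they show that an extremal function which stays away from part of the boundary of its target can be improved. They apply this along balanced disks, and use several such disks through one point to obtain extremal problems for derivatives. We use both devices, in a different direction. Extremality along balanced disks reduces certain problems on $\D^3$ to one variable problems with non-circular targets. Further balanced disks turn conditions on derivatives into conditions on values. Thomas's principle then controls extremals that we cannot compute.

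\section{Preliminaries}\label{prelim}

\subsection{General domains}

An o-minimal expansion of the real field is a class of subsets of the spaces $\R^n$, called \emph{definable}, with the following properties. It contains the semialgebraic sets; it is closed under Boolean operations, products and projections; and its only subsets of $\R$ are the finite unions of points and intervals. A set described by a first order formula in definable sets is again definable. The semialgebraic sets form one such class. We need two facts from \cite[Ch.~3]{vdD}.
\begin{enumerate}
\item[(O1)] A bounded definable function on an interval has one-sided limits at every point, including the endpoints.
\item[(O2)] In a definable family of sets, the finite members have uniformly bounded cardinality.
\end{enumerate}

\begin{lemma}\label{jets}
Let $\alpha_1,\dots,\alpha_m$ be multi-indices and let $N=\sum_j\prod_i(\alpha_{j,i}+1)$. If $\cP_N(\Omega)$ is definable, then so is
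\[
J=\{(a_1,\dots,a_m,\partial^{\alpha_1}f(a_1),\dots,\partial^{\alpha_m}f(a_m)):\ a_j\in\Omega,\ f\in\cS(\Omega)\}.
\]
\end{lemma}

\begin{proof}
The forward difference quotients of orders $\alpha_j$ at the points $a_j$, with step $\eta$, use $N$ values of $f$ in all. By Montel's theorem, $(a,y)\in J$ if and only if, for every $\varepsilon>0$, there are $0<\eta<\varepsilon$ and $f\in\cS(\Omega)$ for which these quotients are within $\varepsilon$ of $y$. This is a first order statement about $\cP_N(\Omega)$.
\end{proof}

Here is the version of Thomas's principle that we shall use. We write $\D(r)$ for the disk of radius $r$ about $0$.

\begin{lemma}\label{thomas}
Let $0<c<C$. Let $K_w$, for $w$ outside a finite subset of $\T$, be a semialgebraic family of closed convex sets with $\D(c)\subset K_w\subset\D(C)$. Among the functions $h\in H^\infty(\D)$ with $h(w)\in K_w$ a.e.\ on $\T$, the maximum of $\Re h(0)$ is attained. Every maximizer satisfies $h(w)\in\partial K_w$ a.e.
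\end{lemma}

\begin{proof}
The competitors form a bounded closed convex subset of $H^2$, so there is a maximizer $h$. If the last assertion fails, there are $\delta>0$ and a set $A\subset\T$ of normalized measure $m>0$ on which $h(w)+\D(2\delta)\subset K_w$. For $0<\varepsilon<1/2$, let $g$ be the outer function with $g(0)>0$ whose modulus is $\delta$ on $A$ and $c\varepsilon$ off $A$. By convexity, $(1-\varepsilon)h+g$ is a competitor. For small $\varepsilon$ we have $g(0)=\delta^m(c\varepsilon)^{1-m}>\varepsilon|h(0)|$, which contradicts maximality.
\end{proof}

\subsection{Balanced disks in the tridisk}

We write points of $\D^3$ as $(z_1,z_2,w)$. A \emph{balanced disk} through $0$ is a set $\{\zeta\tau:\zeta\in\D\}$ with $\tau\in\T^3$. Nodes on such disks were also used by D. Scheinker \cite{Sch} to determine rational inner functions.

\begin{lemma}\label{disks}
Let $X,Y\subset\T$ have six elements each, and let $\cG=X\times Y\times\{1\}$. Let $\zeta_0,\dots,\zeta_n$ be distinct points of $\D$, and let $b_\tau$, $\tau\in\cG$, be Blaschke products of degree $n$. Suppose that $g\in\cS(\D^3)$ and a polynomial $p$ of degree at most $5$ satisfy
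\[
g(\zeta_i\tau)=b_\tau(\zeta_i),\qquad b_\tau(\zeta)=p(\zeta\tau)+O(\zeta^6)
\]
for all $i$ and $\tau$. Then $p$ is the Taylor polynomial of order $5$ of $g$ at $0$.
\end{lemma}

\begin{proof}
A Blaschke product of degree $n$ is the only member of $\cS(\D)$ with its values at $n+1$ points. So $g(\zeta\tau)=b_\tau(\zeta)$ for all $\zeta$. Hence each homogeneous part of $g-p$ of degree at most $5$ vanishes on $\cG$, and is therefore zero.
\end{proof}

We identify trigonometric polynomials with Laurent polynomials. For the rest of this section we assume:

\medskip\noindent
(A) \emph{$\sigma(x)$ is a real trigonometric polynomial of degree $k\ge1$ with $2k$ distinct zeros on $\T$, and $\xi(x,w)$ is a real trigonometric polynomial on $\T^2$, of degree at most $k$ in $x$ and at most $M$ in $w$.}
\medskip

Put
\[
Q=1-2\sigma^2+2i\sigma\xi,\qquad \rho=1-\sigma^2-\xi^2 .
\]
Then $|Q|^2=1-4\sigma^2\rho$ on $\T^2$, so for $v\in\C$
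\begin{equation}\label{identity}
1-|Q+v\sigma^2|^2=\sigma^2\big[\,4\rho-2\Re(v\bar Q)-\sigma^2|v|^2\,\big].
\end{equation}
For $w\in\T$, let $K_w$ be the closed convex set of all $v$ such that
\begin{equation}\label{Kw}
2\Re\big(v\,\overline{Q(x,w)}\big)+\sigma(x)^2|v|^2\le4\rho(x,w)\qquad\text{for all }x\in\T.
\end{equation}
For $v\in H^\infty(\D)$ define
\[
F_v(z_1,z_2,w)=(z_1z_2)^{2k}\,w^M\big[\,Q(z_1/z_2,w)+v(w)\,\sigma(z_1/z_2)^2\,\big].
\]
This is a homogeneous polynomial of degree $4k$ in $(z_1,z_2)$ with coefficients in $H^\infty(\D)$. By \eqref{identity},
\begin{equation}\label{schur}
F_v\in\cS(\D^3)\iff v(w)\in K_w\ \text{ for a.e. }w\in\T .
\end{equation}
For $f\in\cS(\D^3)$, let $f^\sharp$ be the part of $f$ that is homogeneous of degree $4k$ in $(z_1,z_2)$. It is the average of $t^{-4k}f(tz_1,tz_2,w)$ over $t\in\T$, so $f^\sharp\in\cS(\D^3)$.

The next lemma exploits extremality along the balanced disks $z_1=x_jz_2$ in the first two variables, where $x_1,\dots,x_{2k}$ are the zeros of $\sigma$.

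\begin{lemma}\label{rigid}
Assume (A). Let $f\in\cS(\D^3)$ and $\gamma\in\C$, and suppose that $f^\sharp-F_\gamma$ is divisible by $w^{M+1}$. Then $f^\sharp=F_v$ for some $v\in H^\infty(\D)$ with $v(0)=\gamma$.
\end{lemma}

\begin{proof}
With $x=z_1/z_2$, write
\[
f^\sharp=(z_1z_2)^{2k}w^M\big[Q+\gamma\sigma^2+R\big].
\]
Here $R(x,w)$ is a trigonometric polynomial of degree at most $2k$ in $x$, whose coefficients lie in $H^\infty(\D)$ and vanish at $w=0$. For a.e.\ $w\in\T$, the bracket has modulus at most $1$ for all $x=e^{i\theta}$.

At $x=x_j$ the bracket equals $1+R(x_j,w)$. Since $R(x_j,0)=0$, the maximum principle gives $R(x_j,\cdot)\equiv0$. So for a.e.\ $w\in\T$ the bracket takes the value $1$ at $x_j$, where its modulus is maximal. Its $\theta$-derivative there is therefore purely imaginary. The $\theta$-derivative of $Q+\gamma\sigma^2$ at $x_j$ is $2i\xi\,\partial_\theta\sigma$, which is also purely imaginary. Thus $\partial_\theta R(x_j,\cdot)$ is a bounded holomorphic function with imaginary boundary values. It vanishes at $0$, so it vanishes identically.

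We have shown that $R(\cdot,w)$ has a double zero at each $x_j$. By comparing degrees, it is a scalar multiple of $\sigma^2$. Call the scalar $v(w)-\gamma$.
\end{proof}

\section{The tridisk with fixed nodes}\label{fixed}

In this section we take
\[
k=1,\qquad M=0,\qquad \sigma(x)=\Im x,\qquad \xi=3/10,
\]
so that
\[
F_v=z_1^2z_2^2+\tfrac3{10}z_1z_2(z_1^2-z_2^2)+\tfrac14\big(2-v(w)\big)(z_1^2-z_2^2)^2 .
\]
We prove Theorem~\ref{thmA} after three lemmas. Let $K$ be the lens
\[
K=\{v:\ |v-1+\tfrac35i|\le1,\ \ |v-1-\tfrac35i|\le1\},
\]
and let $q(z_1,z_2)=(z_1^4-z_2^4)^2/800$.

\begin{lemma}\label{lens}
We have $K_w=K$ for every $w$. For every constant $v\in K$, we have $|F_v|\le1-|q|$ on $\T^2$.
\end{lemma}

\begin{proof}
The bracket in \eqref{identity} is a quadratic polynomial in $\sigma\in[-1,1]$. Its coefficient of $\sigma^2$ is $-|v-2|^2$, and its values at $\sigma=\pm1$ are $1-|v-1\pm\frac35i|^2$. So $K_w\subset K$, and for $v\in K$ the bracket is at least $|v-2|^2(1-\sigma^2)$. This gives $K_w=K$.

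On $K$ we have $|v-1|\le4/5$, by the parallelogram law, so $|v-2|\ge1/5$. Hence
$1-|F_v|\ge\frac12(1-|F_v|^2)\ge\sigma^2(1-\sigma^2)/50=|q|$.
\end{proof}

The lens has vertices $1\pm4/5$ and interior angles $\pi\kappa$, where
\[
\kappa=\tfrac2\pi\arccos\tfrac35 .
\]
This number is irrational, because $e^{i\pi\kappa/2}=(3+4i)/5$ is not an algebraic integer. A conformal map $\phi$ of $\D$ onto the interior of $K$ is given by
\begin{equation}\label{phi}
\frac{4/5+(\phi(w)-1)}{4/5-(\phi(w)-1)}=\Big(\frac{1+w}{1-w}\Big)^{\kappa},
\end{equation}
that is, $\phi(w)=1+\frac45\tanh(\kappa\operatorname{artanh}w)$.

For $0\le\eta\le1/5$, let $\phi_\eta$ be the conformal map with the same range that satisfies $\phi_\eta(0)=1+i\eta$ and $\phi_\eta'(0)>0$. These maps form a compact subset of the disk algebra, and $\phi_0=\phi$. Since $\phi(i\tan t)=1+\frac45i\tan\kappa t$, evaluating $(1-|w|^2)|\phi'(w)|$ at $w=i\tan t$ gives
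\begin{equation}\label{radius}
R(\eta):=\phi_\eta'(0)=\frac{4\kappa}5\Big(1+\frac{25\eta^2}{16}\Big)\cos\Big(\frac2\kappa\arctan\frac{5\eta}4\Big).
\end{equation}
The function $\phi$ is not algebraic, since the right side of \eqref{phi} has infinitely many branches. Nor is $R$ algebraic. Otherwise $\exp(\frac{2i}\kappa\arctan y)=\big(\frac{1+iy}{1-iy}\big)^{1/\kappa}$ would be algebraic, and it too has infinitely many branches.

Let $p_{\eta,t}$ be the polynomial $F_v$ with $v(w)=1+i\eta+tw$. It has degree at most $5$.

\begin{lemma}\label{cf}
If $g\in\cS(\D^3)$ has $p_{\eta,t}$ as its Taylor polynomial of order $5$ at $0$, then $|t|\le R(\eta)$. If $t=R(\eta)$, then $g^\sharp=F_{\phi_\eta}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{rigid}, $g^\sharp=F_v$ with $v(0)=1+i\eta$, and then $v'(0)=t$. By \eqref{schur} and convexity, $v(\D)\subset K$. Since $v(0)$ is an interior point, $v$ maps into the interior. Apply the Schwarz lemma to $\phi_\eta^{-1}\circ v$.
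\end{proof}

To pass from Taylor coefficients to values, we modify $F_{\phi_\eta}$ so that it becomes a finite Blaschke product on $36$ balanced disks. Formula \eqref{fdef} below is a localized form of the one used by Pfister and Rudin to approximate by rational inner functions (see \cite[Thm.~5.5.1]{Ru} and \cite{Kn}). Fix $X,Y,\cG$ as in Lemma~\ref{disks}, chosen so that $q$ has no zero on $X\times Y$.

\begin{lemma}\label{pin}
There is an integer $n$ with the following property. For every $\eta\in[0,1/5]$ there is $f_\eta\in\cS(\D^3)$ such that $f_\eta-F_{\phi_\eta}$ is divisible by $w^6$, and $\zeta\mapsto f_\eta(\zeta\tau)$ is a Blaschke product of degree $n$ for each $\tau\in\cG$.
\end{lemma}

\begin{proof}
Step 1: We construct two cut-off functions.

By Hermite interpolation of $1/q$, there is a polynomial $H(y_1,y_2)$, divisible by $q$, such that $H-1$ and its gradient vanish on $X\times Y$. On $\T^2$ let
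\[
\Delta(y)=\prod_{(a,b)\in X\times Y}\frac{|y_1-a|^2+|y_2-b|^2}{8}.
\]
This is a trigonometric polynomial with $0\le\Delta\le1$. There is $C\ge1$ such that
\[
|1-H|\le C\Delta,\qquad |H|\le C|q|\qquad\text{on }\T^2 .
\]
Fix $\delta$ with $0<\delta<\min_{X\times Y}|q|$, and let $U=H(1-\Delta)^\ell$. We have $(1+C\Delta)(1-\Delta)^C\le1$, and $\Delta$ is bounded away from $0$ on $\{|q|\le\delta\}$. So for a large integer $\ell$,
\[
|U|\le1-\Delta\ \text{ on }\T^2,\qquad |U|\le|q|/4\ \text{ where }|q|\le\delta .
\]
We now substitute $y=(z_1/w,z_2/w)$ and regard $H,\Delta,U$ as Laurent polynomials in $(z_1,z_2,w)$. The same inequalities hold on $\T^3$.

\medskip
Step 2: We define $f_\eta$.

Let $\varepsilon=\delta/(16C)$. Choose a polynomial $p$ such that $\|\phi_\eta-p\|_\infty\le\varepsilon$ and $\phi_\eta-p$ is divisible by $w^{6+\deg H}$. A de la Vall\'ee Poussin mean of $\phi_\eta$ will do. These means converge uniformly on compact subsets of the disk algebra, so $\deg p$ can be bounded independently of $\eta$. Write
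\[
F=F_{\phi_\eta},\qquad r=F_p,\qquad e=F-r .
\]
Then $r$ is a polynomial and $|e|\le\varepsilon$. The function $eH$ is holomorphic on $\D^3$, continuous on its closure, and divisible by $w^6$.

Let $r^*$ be the Laurent polynomial that equals $\bar r$ on $\T^3$. Let $m=(z_1z_2w)^j$, where $j$ is so large that $mU$ and $mr^*U$ are polynomials divisible by $w^6$. One $j$ serves for all $\eta$. Put
\begin{equation}\label{fdef}
f_\eta=G+e(1-H),\qquad G=\frac{r+mU}{1+mr^*U}.
\end{equation}
At points of $\T^3$ where $|q|>\delta$, Lemma~\ref{lens} gives $|r|\le1-\delta/2$. At the other points $|r|\le1+\varepsilon$ and $|U|\le1/4$. So $|mr^*U|<1$ on $\T^3$, and hence on $\overline\D^3$. Therefore $f_\eta$ is holomorphic on $\D^3$ and continuous on its closure. Moreover
\begin{equation}\label{diff}
f_\eta-F=\frac{mU(1-rr^*)}{1+mr^*U}-eH
\end{equation}
is divisible by $w^6$.

\medskip
Step 3: We have $|f_\eta|\le1$ on $\T^3$.

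Where $|q|\le\delta$, we have $|1-rr^*|\le1$ and $|1+mr^*U|\ge1/2$. So \eqref{diff} gives $|f_\eta-F|\le2|U|+\varepsilon C|q|\le|q|$, and Lemma~\ref{lens} applies. Where $|q|>\delta$,
\[
1-|G|^2=\frac{(1-|r|^2)(1-|U|^2)}{|1+m\bar rU|^2}\ge\frac{\delta\Delta}8 .
\]
So $1-|G|\ge\delta\Delta/16=\varepsilon C\Delta\ge|e(1-H)|$.

\medskip
Step 4: We restrict to the disks.

On $\{\zeta\tau\}$, with $\tau\in\cG$, we have $H=U=1$. For $|\zeta|=1$ we have $|r|<1$ and
\[
f_\eta=m\,\overline{(1+m\bar r)}\,/\,(1+m\bar r).
\]
This is unimodular and has winding number $3j$. So the lemma holds with $n=3j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Derivatives of a holomorphic algebraic function are algebraic, and so are its restrictions to coordinate subspaces. By placing the nodes in $\D^3\times\{0\}$, we may therefore assume $d=3$. Take distinct non-zero points $\zeta_0,\dots,\zeta_n$ of $\D$, and let
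\[
\Lambda=\{\zeta_i\tau:\ 0\le i\le n,\ \tau\in\cG\}.
\]
Note that the Taylor polynomial of order $5$ of $f_\eta$ is $p_{\eta,R(\eta)}$.

(i) Let $f=f_0$. It vanishes at $0$, so it maps into $\D$. Suppose $g\in\cS(\D^3)$ agrees with $f$ on $\Lambda$. By Lemmas~\ref{disks} and \ref{cf}, $g^\sharp=F_\phi$. Comparing coefficients of $z_1^4$, we get
\[
\frac{\partial^4g}{\partial z_1^4}(0,0,w)=6\,\big(2-\phi(w)\big).
\]
As $\phi$ is not algebraic, neither is $g$.

(ii) Let $\Sigma$ be the set of $(\eta,t)\in[0,1/5]\times\R$ for which there are Blaschke products $b_\tau$ of degree $n$, $\tau\in\cG$, such that
\[
\big(b_\tau(\zeta_i)\big)_{i,\tau}\in\cP(\Lambda)\qquad\text{and}\qquad b_\tau(\zeta)=p_{\eta,t}(\zeta\tau)+O(\zeta^6).
\]
Blaschke products of degree $n$ are parametrized by $\T\times\D^n$, and their values and Taylor coefficients are semialgebraic functions of the parameters. So if $\cP(\Lambda)$ is semialgebraic, then so is $\Sigma$. By Lemmas~\ref{disks} and \ref{cf}, $t\le R(\eta)$ on $\Sigma$. By Lemma~\ref{pin}, $(\eta,R(\eta))\in\Sigma$. Hence $R(\eta)=\max\{t:(\eta,t)\in\Sigma\}$ is a semialgebraic function, and so satisfies a non-trivial polynomial equation. We saw after \eqref{radius} that it does not.
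\end{proof}

\section{The tridisk with variable nodes}\label{moving}

The extremals of Section~\ref{fixed} are transcendental, but they are elementary functions. We now let $\xi$ depend on $w$, in such a way that the sets $K_w$ have a jump after rescaling.

\begin{theorem}\label{thmC}
There is $N$ such that $\cP_N(\D^3)$ is not definable in any o-minimal expansion of the real field.
\end{theorem}

On $\T$ let $s(x)=(1-\Re x^3)/4$. Then $0\le s\le1/2$, and the zeros of $s$ are double zeros at the cube roots of unity. By the Fej\'er--Riesz theorem there is a quadratic polynomial $G$, with both zeros in $\D$, such that $G(1)=1$ and $|G(x^3)|^2=1-s(x)^2$ on $\T$. Let
\[
E(x)=xG(x^3),\qquad r(x)=2\Re x-1,\qquad a(w)=\delta\Im w,
\]
where $\delta>0$ will be small, and put
\[
\sigma=\Im E,\qquad \xi=\Re E+rb,\qquad b=as-\tfrac{65}{128}a^2 .
\]
The polynomial $E$ has degree $7$ and all its zeros are in $\D$. So $E|_\T$ winds seven times around $0$, and $\sigma$ has $14$ distinct zeros. Thus (A) holds with $k=7$ and $M=2$.

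\begin{lemma}\label{jump}
If $\delta$ is small enough, then for $w\in\T$ and $a=a(w)$,
\begin{align*}
\D(a^2/128)\subset K_w&\subset\overline{\D(a^2/4)}&&\text{if }\Im w>0,\\
\D(a^2/2)\subset K_w&\subset\overline{\D(17a^2)}&&\text{if }\Im w<0 .
\end{align*}
\end{lemma}

\begin{proof}
If $\omega^3=1$, then $E(\omega)=\omega$ and $r(\omega)\Re E(\omega)=1$. Hence $1-r\Re E=O(\sqrt s)$. Since $1-|E|^2=s^2$,
\[
\rho=s^2-2br\Re E-r^2b^2=(s-a)^2+\frac{a^2}{64}+2b(1-r\Re E)-r^2b^2 .
\]
The last two terms are $O\big(|a|^{1/2}(s^2+a^2)\big)$, uniformly in $x$. The first two make up a positive definite quadratic form in $(s,a)$. So for small $\delta$,
\begin{equation}\label{rho}
\tfrac12\Big[(s-a)^2+\frac{a^2}{64}\Big]\ \le\ \rho\ \le\ 2\Big[(s-a)^2+\frac{a^2}{64}\Big].
\end{equation}
In particular $0\le\rho\le1$ and $|Q|\le1$. If $|v|\le\min_x\rho(x,w)$, the left side of \eqref{Kw} is at most $3|v|$, so $v\in K_w$. By \eqref{rho} this minimum is at least $a^2/128$, and it is at least $a^2/2$ when $a<0$. This proves the inclusions on the left.

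For each cube root of unity $\omega$, let $x_\omega$ be a point nearest to $\omega$ at which $s=\max(a,0)$. When $x=\omega$ and $a=0$ we have $Q=(\xi+i\sigma)^2=\omega^2$. So for small $\delta$ we have $|Q(x_\omega,w)-\omega^2|\le1/4$ for all $w$. Given $v\in K_w$, choose $\omega$ with $\Re(v\bar\omega^2)\ge|v|/2$. Then \eqref{Kw} at $x_\omega$ gives $|v|\le8\rho(x_\omega,w)$. By \eqref{rho}, this is at most $a^2/4$ if $a>0$, and at most $17a^2$ if $a<0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Fix $\delta$ as in Lemma~\ref{jump}. Call $v\in H^\infty(\D)$ \emph{admissible} if $v(0)=0$ and $v(w)\in K_w$ a.e.\ on $\T$. We maximize $\Re v'(0)$ over the admissible functions.

\medskip
Step 1: There is a maximizer, and every maximizer has $v(w)\in\partial K_w$ a.e.

Let $\psi(w)=\delta^2w(1-w^2)^2/4$, so that $|\psi|=a^2$ on $\T$. If $v$ is admissible, then $h=v/\psi$ has bounded boundary values by Lemma~\ref{jump}. As $1-w^2$ is outer, $h\in H^\infty(\D)$. So the admissible functions are exactly the products $\psi h$ with $h\in H^\infty(\D)$ and $h(w)\in K_w/\psi(w)$ a.e. Since $v'(0)=\delta^2h(0)/4$, Lemma~\ref{thomas} applies. For a maximizer it also gives, with Lemma~\ref{jump},
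\begin{equation}\label{hjump}
|h|\le\tfrac14\ \text{ a.e. on the upper semicircle},\quad |h|\ge\tfrac12\ \text{ a.e. on the lower one}.
\end{equation}

Step 2: The maximizer is unique.

If $v_1$ and $v_2$ are maximizers, so is their average. For a.e.\ $w$ the average lies in $\partial K_w$, so it gives equality in \eqref{Kw} at some $x$. If $\sigma(x)\ne0$, strict convexity gives $v_1(w)=v_2(w)$. If $\sigma(x)=0$, then $Q(x,w)=1$ and $\Re v_1(w)=\Re v_2(w)=2\rho(x,w)$. So $v_1-v_2$ has imaginary boundary values. It vanishes at $0$, hence everywhere.

\medskip
Step 3: There is $N$ such that, if $\cP_N(\D^3)$ is definable, then so is the maximizer.

Consider the functions $f\in\cS(\D^3)$ for which $f^\sharp-F_0$ is divisible by $w^3$. This condition prescribes finitely many derivatives of $f$ at $0$. By Lemma~\ref{rigid} and \eqref{schur}, the resulting functions $f^\sharp$ are exactly the $F_v$ with $v$ admissible. The coefficient of $z_1^{28}$ in $F_v$ is $P(w)+cw^2v(w)$, for a fixed polynomial $P$ and a constant $c\ne0$. So $v'(0)$ can be read off from $\partial_{z_1}^{28}\partial_w^3f(0)$, and $v(w)$ from $\partial_{z_1}^{28}f(0,0,w)$. By Lemma~\ref{jets}, for a suitable $N$ the set
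\[
\{(v'(0),w,v(w)):\ v\text{ admissible},\ 0<|w|<1\}
\]
is definable whenever $\cP_N(\D^3)$ is. By Step 2, so is the graph of the maximizer.

\medskip
Step 4: The maximizer is not definable.

Otherwise $h=v/\psi$ is definable. By (O1), it has a radial limit at every point of $\T$. The boundary function is again definable, so it has limits at $1$ from above and from below. These differ, by \eqref{hjump}. Since $h$ is the Poisson integral of its boundary function, it then has different limits along different segments in $\D$ that end at $1$. By Lindel\"of's theorem, this is impossible for a bounded holomorphic function.
\end{proof}

\section{$\Omega$ is not a polydisk}\label{ball}

\begin{theorem}\label{thmD}
Let $\Omega$ be a bounded symmetric domain that is not a polydisk. Then $\cP_8(\Omega)$ is not definable in any o-minimal expansion of the real field.
\end{theorem}

We use the following facts from Jordan theory \cite{Lo}, \cite[Lemma 1.1]{FR}. The domain $\Omega$ has an irreducible factor of dimension at least $2$. A minimal tripotent $e$ of this factor has norm $1$, and it gives a Peirce decomposition
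\[
\C^d=\C e\oplus V_{1/2}\oplus V_0,\qquad z=\ell(z)e+z_{1/2}+z_0,
\]
with $V_{1/2}\ne\{0\}$. Put $\nu(w)=\sqrt{1-|w|^2}$. Then:
\begin{enumerate}
\item[(J1)] For $t\in\T$, the map $z\mapsto\ell(z)e+tz_{1/2}+t^2z_0$ is an isometry.
\item[(J2)] For $w\in\D$ there is an automorphism $g_w$ of $\Omega$ with $g_w(0)=we$, whose derivative at $0$ acts on $V_{1/2}$ as multiplication by $\nu(w)$.
\end{enumerate}
For the Euclidean ball, $e$ is any unit vector, $V_{1/2}=e^\perp$, and $g_w$ is the usual M\"obius map.

Fix a unit vector $u\in V_{1/2}$. For $c$ holomorphic on $\D$ let $\|c\|=\sup_\D\nu|c|$, and let $\cB=\{c:\|c\|\le1\}$.

\begin{lemma}\label{trace}
The functions $w\mapsto Df(we)u$, for $f\in\cS(\Omega)$, are exactly the members of $\cB$.
\end{lemma}

\begin{proof}
The Schwarz lemma for $\zeta\mapsto f(g_w(\zeta u))$ gives $\nu(w)|Df(we)u|\le1$.

Conversely, let $z\in\Omega$ and $w=\ell(z)$. By (J1) and the maximum principle, $t\mapsto we+tz_{1/2}+t^2z_0$ maps $\overline\D$ into $\Omega$. Composing with $g_w^{-1}$ and applying the Schwarz lemma, we get $\|z_{1/2}\|\le\nu(\ell(z))$. Let $\beta$ be a linear functional of norm $1$ on $V_{1/2}$ with $\beta(u)=1$. For $c\in\cB$, the function $f(z)=\beta(z_{1/2})\,c(\ell(z))$ lies in $\cS(\Omega)$ and has $Df(we)u=c(w)$.
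\end{proof}

For $0<t<1$ let
\[
L_t(c)=c'(0)+\nu(t)c(t),\qquad M_t=\max_{c\in\cB}|L_t(c)| .
\]
Call $c\in\cB$ \emph{$t$-extremal} if $L_t(c)=M_t$. Let $Z(c)=\{w\in\D:\nu(w)|c(w)|=1\}$, and let $E_t$ be the intersection of the sets $Z(c)$ over all $t$-extremals. Contact sets of this kind are a standard tool for the unit ball of the Bloch space \cite{CW,RW,Bo}. The proof of Lemma~\ref{finite} is modelled on the rigidity, known in that setting, of functions whose contact set contains a closed curve.

\begin{lemma}\label{limit}
Let $c_t$ be any choice of $t$-extremals. As $t\to1$, we have $c_t(w)\to2w$ locally uniformly, and $\nu(t)c_t(t)\to1$.
\end{lemma}

\begin{proof}
If $c\in\cB$, then $|c|\le\sqrt2$ on the circle $|w|=1/\sqrt2$. By Cauchy's estimate $|c'(0)|\le2$, and $c'(0)=2$ only for $c=2w$, which has norm $1$. In particular $M_t\le3$.

The function $k_t(w)=\nu(t)/(1-tw)$ has norm $1$ and tends to $0$ locally uniformly. Since $2|w|\nu(w)\to0$ as $|w|\to1$, it follows that $\|2w+k_t\|\to1$. But $L_t(2w+k_t)\ge3$, so $M_t\to3$. Hence $c_t'(0)\to2$ and $\nu(t)c_t(t)\to1$. Montel's theorem finishes the proof.
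\end{proof}

Let $A=\{|w|\le9/10\}$. The function $2|w|\nu(w)$ is less than $1$ off the circle $|w|=1/\sqrt2$. So Lemma~\ref{limit} has the following consequences for $t$ near $1$.
\begin{enumerate}
\item[(a)] $Z(c_t)\cap A\subset\{3/5<|w|<4/5\}$.
\item[(b)] The points of $Z(c_t)\setminus A$ tend uniformly to $\T$ as $t\to1$.
\item[(c)] $c_t$ has exactly one zero $a_t$ in $A$. It is simple, and $a_t\to0$.
\end{enumerate}

\begin{lemma}\label{finite}
For $t$ near $1$, the set $E_t\cap A$ is finite.
\end{lemma}

\begin{proof}
We show that $Z(c_t)\cap A$ is finite. Near a point $p\in Z(c_t)$, the function $U=\log(\nu|c_t|)$ is real analytic and has negative Laplacian. So one of its two first partial derivatives has non-zero gradient at $p$. Both of them vanish on $Z(c_t)$, where $U$ is maximal. Hence, near $p$, the set $Z(c_t)$ lies on a smooth real analytic arc. Restricting $U$ to this arc, we see that either $p$ is isolated in $Z(c_t)$, or $Z(c_t)$ coincides with the arc near $p$.

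Suppose $Z(c_t)\cap A$ is infinite. By (a), its non-isolated points form a non-empty compact $1$-manifold without boundary. So it contains a Jordan curve $\Gamma$. Let $m$ be the M\"obius involution that interchanges $0$ and $a_t$, and let $c=(c_t\circ m)(m')^{1/2}$. Then $\nu|c|=(\nu|c_t|)\circ m$, so $c\in\cB$ and $m(\Gamma)\subset Z(c)$. On $m(\Gamma)$ the gradient of $\log(\nu|c|)$ vanishes, which means that
\[
\frac{wc'(w)}{c(w)}=\frac{|w|^2}{1-|w|^2}.
\]
By (c), the left side is holomorphic on the disk $m(A)$ and equals $1$ at $0$. It is real on a Jordan curve in this disk, so it is constant. Thus $c(w)=\lambda w$ with $|\lambda|\le2$, and $\nu(t)|c_t(t)|\le2\nu(m(t))$. The right side tends to $0$ as $t\to1$, because $a_t\to0$. For $t$ near $1$ this contradicts Lemma~\ref{limit}.
\end{proof}

\begin{lemma}\label{large}
The cardinality of $E_t\cap A$ tends to infinity as $t\to1$.
\end{lemma}

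\begin{proof}
We first show that $L_t$ is controlled by values on $E_t$. Embed the polynomials in $C_0(\D)$ by $g\mapsto\nu g$. By the Hahn--Banach theorem, there is a measure $\mu$ on $\D$ with $\|\mu\|\le M_t$ and $L_t(g)=\int\nu g\,d\mu$ for all polynomials $g$. The Fej\'er means of a function in $\cB$ stay in $\cB$, so by dominated convergence the formula holds on $\cB$. If $c$ is $t$-extremal, then
\[
M_t\le\int\nu|c|\,d|\mu|\le\|\mu\|\le M_t ,
\]
so the support of $\mu$ lies in $Z(c)$. It therefore lies in $E_t$, and for every polynomial $g$,
\begin{equation}\label{norming}
|g'(0)|\le\nu(t)|g(t)|+3\sup_{E_t}\nu|g| .
\end{equation}

Suppose that $E_t\cap A$ has at most $n$ points for a sequence of $t$ tending to $1$. Let
\[
g_t(w)=w\prod_{p\in E_t\cap A}(w-p).
\]
Then $|g_t|\le2^n$ on $\D$. By (b), the right side of \eqref{norming} for $g_t$ tends to $0$. By (a), the left side is at least $(3/5)^n$. This is a contradiction.
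\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}]
Suppose that $\cP_8(\Omega)$ is definable. Use linear coordinates in which $e$ and $u$ are the first two basis vectors. Apply Lemma~\ref{jets} to $\partial_1\partial_2f(0)$, $\partial_2f(te)$ and $\partial_2f(we)$, which requires $4+2+2$ nodes. By Lemma~\ref{trace}, the set
\[
\{(t,w,c'(0),c(t),c(w)):\ 0<t<1,\ w\in\D,\ c\in\cB\}
\]
is definable. Hence so are the function $M_t$ and the family $E_t\cap A$. Lemmas~\ref{finite} and \ref{large} now contradict (O2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
For $\D$ and $\D^2$, use Pick's theorem, Theorem~\ref{agler} and the Tarski--Seidenberg theorem. For $d\ge3$, the set $\cP_N(\D^3)$ is a linear slice of $\cP_N(\D^d)$, so Theorem~\ref{thmC} applies. All other domains are covered by Theorem~\ref{thmD}. Finally, $\cP_N(\Omega)$ is a projection of $\cP_{N+1}(\Omega)$, so non-definability persists as $N$ increases.
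\end{proof}

\section{Examples and remarks}

\begin{example}
By Lemma~\ref{cf}, and by considering $F_v$ with $v(w)=\phi(\lambda w)$ and $|\lambda|\le1$, the polynomial
\[
\tfrac14(z_1^2+z_2^2)^2+\tfrac3{10}z_1z_2(z_1^2-z_2^2)-\tfrac t4\,w\,(z_1^2-z_2^2)^2
\]
is the Taylor polynomial of order $5$ of a function in $\cS(\D^3)$ if and only if
\[
|t|\le\frac{4\kappa}5=\frac8{5\pi}\arccos\frac35 .
\]
Since $\kappa$ is irrational and $i^\kappa=(3+4i)/5$, the Gelfond--Schneider theorem shows that this bound is transcendental.
\end{example}

\begin{remark}
Problems that are not extremal do have rational solutions, but there is no bound for the degree, even with the nodes fixed. Let $f$ and $\Lambda$ be as in Theorem~\ref{thmA}. For $0<t<1$, the data $tf|_\Lambda$ lie in the interior of $\cP(\Lambda)$, so they are interpolated by a polynomial in $\cS(\D^d)$. The least degree of a rational solution tends to infinity as $t\to1$. Otherwise a normal limit of rational solutions of bounded degree would be a rational solution for $t=1$.
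\end{remark}

\begin{remark}
The set $\Lambda$ has $36(n+1)$ points, and we have not estimated $n$. By \cite{Ko,Kn3}, a counterexample to Question~\ref{q1} needs at least four nodes; we do not know whether four suffice. Our results also leave open whether every solvable Pick problem on $\D^3$ has a solution that is inner, though perhaps transcendental (see \cite{BC}).
\end{remark}

\end{document}
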